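\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\cI}{\mathcal I}\newcommand{\cX}{\mathcal X}\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cB}{\mathcal B}\newcommand{\cA}{\mathcal A}
\newcommand{\bU}{\mathbf U}\newcommand{\ii}{\mathbf i}
\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\gr}{gr}
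\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Cox}{Cox}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[The Cox ring of the local model]{Classification of Iwahori-Equivariant Degenerations via the Cox Ring of the Local Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the flag variety attached to a minuscule cocharacter of an unramified group. We prove that every model of $X$ with reduced special fibre on which the Iwahori group scheme acts is Cohen--Macaulay. We construct all the projective ones and show that they are finite in number. This class contains the local models of all parahoric levels and all their equivariant modifications with reduced special fibre.

These results come from a computation of the Cox ring of the Iwahori local model. It is finitely generated, factorial and Gorenstein, and it has a basis of rescaled dual canonical basis vectors. The order of such a vector along a component of the special fibre is, up to a linear term, a tropical Pl\"ucker coordinate on a flag variety of the Langlands dual group. The proofs are uniform in the root system and in the characteristic.
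\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Local models and their modifications}
The singularities of a Shimura variety with parahoric level at $p$ are those of a local model, which is a projective degeneration of a flag variety. Through the work of G\"ortz \cite{Go01}, Pappas--Zhu \cite{PZ}, Haines--Richarz \cite{HR}, Ansch\"utz--Gleason--Louren\c co--Richarz \cite{AGLR} and others, local models are known to be normal and Cohen--Macaulay, with reduced special fibre. He--Schremmer--Yu \cite{HSY} recently gave a uniform proof of Cohen--Macaulayness, which covers the last open cases. They shell the admissible set, which indexes the affine Schubert varieties in the special fibre.

For arithmetic purposes one often has to change the model. A modification of the local model can be carried over to the Shimura variety when it is equivariant. Such modifications were constructed by Genestier \cite{Ge}, Faltings \cite{Fa}, G\"ortz \cite{Go04}, Gora \cite{Gor} and Yang--Zachos--Zhao \cite{YZZ1,YZZ2}, mostly by blowing up Schubert varieties. Their special fibres are no longer unions of affine Schubert varieties, so the admissible set does not describe them. Each has been studied through its own equations.

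This leads to the problem treated here: describe all equivariant degenerations of the flag variety at once, and determine how singular they can be.

\subsection{Iwahori models}
Let $O$ be a complete discrete valuation ring with uniformizer $\varpi$, fraction field $L$ and algebraically closed residue field $k$. Let $G$ be a split semisimple simply connected group with Weyl group $W$, and let $\cI$ be its Iwahori group scheme over $O$. Fix a nonzero dominant minuscule coweight $\mu$, and let $X=G/P$ be the associated flag variety.

\begin{definition*}
An \emph{Iwahori model} of $X$ is a flat separated $O$-scheme of finite type with generic fibre $X_L$ and reduced special fibre, such that the action of $G_L$ on $X_L$ extends to an action of $\cI$.
\end{definition*}

Consider a reductive group over a local field that splits over an unramified extension, together with a minuscule cocharacter. After base change to the completed maximal unramified extension, its local model of any parahoric level \cite{PZ,HPR,AGLR} is an Iwahori model. So is every equivariant modification with reduced special fibre. We write $M$ for the local model of Iwahori level.

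Put $\Gamma=W\mu$. Each $\gamma\in\Gamma$ indexes a Schubert variety in $X_k$. Blowing it up in $X_O$ defines a valuation $v_\gamma$, and these are the valuations of the components of $M_k$. For a line bundle $\cL_\lambda$ on $X$ and $a\in\Z^\Gamma$, set
\[
\cR_{(\lambda,a)}=\{f\in H^0(X_L,\cL_\lambda)\mid v_\gamma(f)+a_\gamma\ge0\text{ for all }\gamma\in\Gamma\},\qquad
\cR=\bigoplus_{(\lambda,a)}\cR_{(\lambda,a)}.
\]
Then $\cR$ is a Laurent polynomial ring in one variable over the Cox ring $\Cox(M)$. It records the sections of all Weil divisors on $M$, not only those of line bundles.

\subsection{Main results}

\begin{alphatheorem}[Theorems \ref{thm:CM} and \ref{thm:class}]\label{thmA}\leavevmode
\begin{enumerate}
\item Every Iwahori model $\cX$ is normal and Cohen--Macaulay. For every Weil divisor $E$ on $\cX$, the algebra $\bigoplus_{j\ge0}\cO_\cX(jE)$ is finitely generated and Cohen--Macaulay.
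\item The projective Iwahori models are exactly the schemes $\Proj\bigoplus_{j\ge0}\cR_{(j\lambda,ja)}$ with $\cL_\lambda$ ample. There are only finitely many of them.
\end{enumerate}
\end{alphatheorem}

Thus, for these groups, equivariance and reducedness alone force Cohen--Macaulayness. Theorem~\ref{thmA} follows from the structure of $\cR$.

\begin{alphatheorem}[Theorems \ref{thm:ring} and \ref{thm:UFD}]\label{thmB}
The Cox ring of the Iwahori local model is a finitely generated, factorial, Gorenstein $O$-algebra. Each of its graded pieces has an $O$-basis consisting of dual canonical basis vectors multiplied by powers of $\varpi$.
\end{alphatheorem}

The powers of $\varpi$ are given by the Langlands dual group $\check G$. The set $\Gamma$ is the set of weights of a minuscule representation of $\check G$. So it indexes both the components of $M_k$ and the Pl\"ucker coordinates $\Delta_\gamma$ on a flag variety of $\check G$. A canonical basis vector $b$ for $G$ can be viewed as a tropical point of the unipotent group of $\check G$, at which $\Delta_\gamma$ has a tropical value $\Delta_\gamma^{\rm trop}(b)$.

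\begin{alphatheorem}[Theorem \ref{thm:order}]\label{thmC}
Let $f=\sum c_b\,b^*_\lambda$ be the expansion of $f\in H^0(X_L,\cL_\lambda)$ in the dual canonical basis, and let $\nu_b$ be the weight of the vector dual to $b^*_\lambda$. Then for all $\gamma\in\Gamma$,
\[
v_\gamma(f)=\min_b\Big(\val(c_b)+\<\lambda,\mu\>-\<\nu_b,\gamma\>+\Delta_\gamma^{\rm trop}(b)\Big).
\]
\end{alphatheorem}

In the Siegel case, for example, the $2^g$ components of $M_k$ correspond in this way to the spinor coordinates for $\mathrm{Spin}_{2g+1}$.

We draw three consequences.
\begin{itemize}
\item The special fibre of each projective Iwahori model is described by a subdivision of a convex polytope, and all intersections of its components are reduced (Theorem~\ref{thm:poly}).
\item Integral models of Shimura varieties at Iwahori level have small Cohen--Macaulay modifications on which the closures of the maximal Kottwitz--Rapoport strata become $\Q$-Cartier (Corollary~\ref{cor:Sh}).
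\item The simultaneous symbolic Rees algebra of all Schubert varieties in $X_k$ is finitely generated and Cohen--Macaulay (Corollary~\ref{cor:symb}).
\end{itemize}

\subsection{Methods and Ingredients}
The proof has three steps.
\begin{itemize}
\item \textbf{The possible components (Section~\ref{sec:models}).} The group $\cI(O)$ has finitely many orbits on $X(L)$. By Hensel's lemma, every component of the special fibre of an Iwahori model is therefore one of the $v_\gamma$.
\item \textbf{Simultaneous diagonalization (Section~\ref{sec:deg} and \S\ref{sec:order}).} Each $v_\gamma$ defines a lattice in $H^0(X_L,\cL_\lambda)$. Three or more lattices need not have a common adapted basis. We show that these lattices do, because they come from bar-invariant left ideals of the quantum group. The resulting functions on the canonical basis are the support functions of Mirkovi\'c--Vilonen polytopes. Their relation with tropical minors is due to Berenstein--Zelevinsky \cite{BZ} and Kamnitzer \cite{Ka}, and the compatibility of the dual canonical basis with these polytopes is studied by Baumann \cite{Ba}. Section~\ref{sec:deg} proves the integral form of these facts that we need. The new point is that they compute the valuations $v_\gamma$.
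\item \textbf{Passage to a semigroup ring (\S\ref{sec:semi}).} Here we follow the method of Caldero \cite{Ca} and Alexeev--Brion \cite{AB}, and apply Hochster's theorem. Finiteness of the set of models is then the variation of quotients argument of Hu--Keel \cite{HK}.
\end{itemize}

Theorem~\ref{thmC} has the shape of the duality between divisors and functions in the mirror symmetry of cluster varieties; see Gross--Hacking--Keel--Kontsevich \cite{GHKK} and, for Grassmannians, Rietsch--Williams \cite{RW}. We do not use cluster theory. Mirkovi\'c--Vilonen polytopes also occur in Zhou's work \cite{Zh} on the central degeneration, in a different role, as moment polytopes of degenerating cycles.

\subsection{Further Directions}
Our results require that the group split over an unramified extension and that $\mu$ be minuscule. We prove nothing for ramified groups or for other $\mu$, and in these two directions the theorem of \cite{HSY} is more general. It would be interesting to know whether the Cox ring of every local model is finitely generated.

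We also do not count the projective Iwahori models. Theorem~\ref{thm:class} gives a finite polyhedral decomposition of the set of pairs $(\lambda,a)$ such that the model is constant on each piece, but different pieces may give the same model.

\section{Preliminary}

\subsection{Flag varieties and their sections}
We regard $G$ as a group scheme over $\Z$. Let $T\subset B=TN$ be a maximal torus and a Borel subgroup, with simple roots $\alpha_i$, and let $w_0\in W$ be the longest element. We choose lifts $\dot w\in G(\Z)$ of the elements $w\in W$. Coweights are cocharacters of the adjoint torus. By assumption $\<\alpha,\mu\>\in\{0,1\}$ for every positive root $\alpha$. The parabolic subgroup $P\supset B$ has the roots $\alpha$ with $\<\alpha,\mu\>\ge0$. We put $d=\dim X_k$ and normalize $\val(\varpi)=1$.

For $\gamma=w\mu\in\Gamma$, let $x_\gamma=\dot wP\in X(\Z)$. Let $N_\gamma$ be the product of the root subgroups with $\<\alpha,\gamma\>=-1$. It is a vector group, and the orbit map $N_\gamma\to X$ of $x_\gamma$ is an open immersion. The Schubert variety $X_\gamma\subset X_k$ is the closure of $N_kx_\gamma$.

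Let $\Lambda=X^*(P)\cong\Pic(X_L)$. The sections of $\cL_\lambda$ over $\Z$ form the module
\[
R_\lambda=\{f\in\Z[G]\mid f(gp)=f(g)\lambda(p)\text{ for }p\in P\}.
\]
It vanishes unless $\lambda$ is dominant. For dominant $\lambda$ it is dual to the Weyl module $V(\lambda)$, through $f(g)=\<f,g\xi_\lambda\>$, where $\xi_\lambda$ is the highest weight vector. Its formation commutes with base change \cite[II.2, II.4, II.8]{Ja}.

The group scheme $\cI$ is the dilatation of $G_O$ along $B_k$. It is smooth and affine with connected fibres, and $I=\cI(O)$ is the preimage of $B(k)$ in $G(O)$.

\subsection{The canonical basis}\label{sec:can}
Let $\cA=\Z[q,q^{-1}]$. Let $\bU=\bigoplus_\beta\bU_\beta$ be the $\cA$-form of the positive part of the quantized enveloping algebra, with its bar involution and its canonical basis $\cB$. Put $r=\ell(w_0)$ and $\N=\Z_{\ge0}$.

A reduced word $\ii=(i_1,\dots,i_r)$ for $w_0$ lists the positive roots as $\beta_l=s_{i_1}\cdots s_{i_{l-1}}\alpha_{i_l}$. It defines PBW monomials
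\[
p_\ii(n)=E_{\beta_1}^{(n_1)}\cdots E_{\beta_r}^{(n_r)},\qquad n\in\N^r,
\]
with the conventions of \cite[\S3.1]{BZ}. We use the following standard facts.

\begin{itemize}
\item[(C1)] The $p_\ii(n)$ form an $\cA$-basis of $\bU$. For each $j$, those with $n_1=\dots=n_j=0$ span a subalgebra. See \cite[Chapters 40 and 41]{Lu} and \cite{LS}.
\item[(C2)] The basis $\cB$ consists of bar-invariant elements $b_\ii(n)$, $n\in\N^r$, of weight $\wt b_\ii(n)=\sum n_l\beta_l$. They satisfy
\[
b_\ii(n)\in p_\ii(n)+\sum_{n'>n}q^{-1}\Z[q^{-1}]\,p_\ii(n'),
\]
where $>$ is the lexicographic order. See \cite[\S3.1]{BZ} and \cite[\S4]{Ki}.
\item[(C3)] Let $\check G$ be the simply connected complex group with the dual root system, and let $\check y_i(t)$ be its negative simple root subgroups. Put $\check y_\ii(t)=\check y_{i_1}(t_1)\cdots\check y_{i_r}(t_r)$. The components of $\check y_{\ii'}^{-1}\circ\check y_\ii$ are subtraction-free rational functions. The map $b_{\ii'}^{-1}\circ b_\ii$ is their tropicalization, obtained by replacing $(+,\times,\div)$ with $(\min,+,-)$. See \cite[Theorem~5.2]{BZ}.
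\end{itemize}

For a ring $A$, let $\bU_A$ be the specialization of $\bU$ along $\cA\to A$, $q\mapsto1$. Then $\bU_\Z$ is the algebra of distributions on $N$, and its graded dual is $\Z[N]$. Let $\{b^*\}$ be the basis of $\Z[N]$ dual to $\cB$.

\begin{itemize}
\item[(C4)] For $b\in\cB$, let $\varepsilon_i(b)=n_r$, where $b=b_\ii(n)$ and $\ii$ is any word with $\beta_r=\alpha_i$. For dominant $\lambda$, put $\lambda_i^*=-\<w_0\lambda,\alpha_i^\vee\>$ and
\[
\cB(\lambda)=\{b\in\cB\mid\varepsilon_i(b)\le\lambda^*_i\text{ for all }i\}.
\]
The vectors $b\,\dot w_0\xi_\lambda$ with $b\in\cB(\lambda)$ form a $\Z$-basis of $V(\lambda)$, and the other elements of $\cB$ kill $\dot w_0\xi_\lambda$. See \cite[14.4.11]{Lu} and \cite[\S3.1]{BZ}.
\end{itemize}

We write $\{b^*_\lambda\}$ for the dual basis of $R_\lambda$, and $\nu_b=w_0\lambda+\wt b$. The ring homomorphism $\bigoplus R_\lambda\to\Z[N]$ that sends $f$ to $x\mapsto f(x\dot w_0)$ is injective on each $R_\lambda$ and sends $b^*_\lambda$ to $b^*$.

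\subsection{Filtered rings}

\begin{lemma}\label{lem:filt}
Let $A$ be an $O$-algebra with an exhaustive increasing algebra filtration $(F_p)_{p\ge0}$. If $\gr A$ is finitely generated over $O$ and Cohen--Macaulay, then so is $A$. If $\gr A$ is reduced, then so is $A$.
\end{lemma}

\begin{proof}
The Rees algebra $A'=\bigoplus F_py^p$ is generated by $y$ and by lifts of homogeneous generators of $\gr A=A'/yA'$. Since $y$ is a nonzerodivisor, $A'$ is Cohen--Macaulay at the primes containing $y$. Every homogeneous prime lies in such a prime, because $y$ has positive degree. Hence $A'$ is Cohen--Macaulay \cite[2.1.27]{BH}. Now use $A'/(y-1)=A$ and $A'[y^{-1}]=A[y^{\pm1}]$. The last assertion follows by taking leading terms.
\end{proof}

\section{The components of an Iwahori model}\label{sec:models}

\subsection{The valuations $v_\gamma$}\label{sec:val}
The kernel of $G(O)\to G(k)$ acts transitively on each fibre of $X(O)\to X(k)$. So $Ix_\gamma$ is the preimage of the Schubert cell $N(k)x_\gamma$, and
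\begin{equation}\label{eq:orbits}
X(L)=X(O)=\bigsqcup_{\gamma\in\Gamma}Ix_\gamma,\qquad Ix_\gamma=N(O)\,N_\gamma(\varpi O)\,x_\gamma .
\end{equation}
Here $N_\gamma(\varpi O)$ is the kernel of $N_\gamma(O)\to N_\gamma(k)$.

For $\gamma=w\mu$ and a rational function $f$ on $G_L$, let $v_\gamma(f)$ be the order of $g\mapsto f(g\dot w)$ along the prime divisor $\cI_k\subset\cI$. This is a valuation. We apply it only to rational sections of the $\cL_\lambda$, including rational functions on $X_L$, and there it depends only on $\gamma$. Since $I\to\cI(k)$ is surjective and $k$ is algebraically closed,
\begin{equation}\label{eq:min}
v_\gamma(f)=\min_{g\in I}\val f(g\dot w)\qquad\text{for }f\in R_\lambda\otimes L.
\end{equation}

In the root coordinates $c_\alpha$ of the chart $N_\gamma x_\gamma$, the orbit $Ix_\gamma$ is the polydisc on which $c_\alpha\in O$ for $\alpha>0$ and $c_\alpha\in\varpi O$ for $\alpha<0$. The ideal of $X_\gamma$ in this chart is generated by $\varpi$ and the $c_\alpha$ with $\alpha<0$. Hence $v_\gamma$ is the order of vanishing at the generic point of $X_\gamma$ in the regular scheme $X_O$. In particular, the $v_\gamma$ are distinct.

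\subsection{The possible components}
An Iwahori model is integral, because it is flat with integral generic fibre. It is normal, because its generic fibre is normal and its special fibre is reduced.

\begin{proposition}\label{prop:comp}
Let $\cX$ be an Iwahori model and let $Y$ be an irreducible component of $\cX_k$. Then $\ord_Y=v_\gamma$ for a unique $\gamma\in\Gamma$.
\end{proposition}

\begin{proof}
Let $Y^\circ$ be the intersection of $Y$ with the smooth locus of $\cX$ over $O$. It is dense in $Y$, since $\cX_k$ is reduced. By Hensel's lemma, every point of $Y^\circ(k)$ lifts to $\cX(O)$. The set $\cX(O)$ is an $I$-stable subset of $X(L)$. By \eqref{eq:orbits}, it follows that $Y^\circ(k)$ is covered by the $\cI(k)$-orbits of the reductions of those $x_\gamma$ that lie in $\cX(O)$.

The group $\cI_k$ is connected, so it preserves $Y$. One of these finitely many orbits is therefore dense in $Y$. For the corresponding $\gamma$, the morphism $\cI\to\cX$, $g\mapsto gx_\gamma$, sends the generic point of $\cI_k$ to the generic point of $Y$. This gives a local inclusion of discrete valuation rings, and $\varpi$ is a uniformizer in both. Hence $\ord_Y=v_\gamma$.
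\end{proof}

For an open subset $U$ of an Iwahori model, let $\Gamma_U\subset\Gamma$ be the set that indexes the components of $U_k$.

\subsection{The Cox ring}\label{sec:cox}
The special fibre of $M$ has $|\Gamma|$ components, one for each maximal element of the admissible set \cite{PZ,AGLR}. Thus $\Gamma_M=\Gamma$.

A pair $D=(\lambda,a)\in\Lambda\times\Z^\Gamma$ defines a reflexive sheaf of rank one on $M$. Its local sections are the sections $f$ of $\cL_\lambda$ with $v_\gamma(f)+a_\gamma\ge0$ along the components that occur, and its global sections are $\cR_D$. Every reflexive sheaf of rank one arises in this way. It is trivial exactly when $D$ is a multiple of $(0,\mathbf 1)$, where $\mathbf 1=(1,\dots,1)$. The element $u=\varpi^{-1}\in\cR_{(0,\mathbf 1)}$ is a unit of $\cR$. Therefore
\[
\Cox(M)=\cR/(u-1),\qquad \cR\cong\Cox(M)[u^{\pm1}].
\]
We write $e_\gamma\in\cR$ for the constant function $1$ placed in degree $(0,\delta_\gamma)$, where $\delta_\gamma\in\Z^\Gamma$ is the standard basis vector. Then $\prod_\gamma e_\gamma=\varpi u$.

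\begin{example}
Let $X=\mathrm{Gr}(2,4)$, and identify $\Gamma$ with the set of two-element subsets of $\{1,2,3,4\}$, so that $X_{12}$ is a point. The orders $v_\gamma(p_J)$ of the Pl\"ucker coordinates are as follows.
\[
\begin{array}{c|cccccc}
\gamma&p_{12}&p_{13}&p_{14}&p_{23}&p_{24}&p_{34}\\\hline
12&0&1&1&1&1&2\\
13&0&0&1&1&1&1\\
14&0&0&0&1&1&1\\
23&0&0&1&0&1&1\\
24&0&0&0&0&0&1\\
34&0&0&0&0&0&0
\end{array}
\]
The standard monomials are not adapted to these valuations. Indeed, $p_{13}p_{24}$ and $p_{12}p_{34}$ have $v_{13}=1$, while their difference $p_{14}p_{23}$ has $v_{13}=2$.

Up to sign, the dual canonical basis consists of the monomials not divisible by $p_{13}p_{24}$. Let $P_J\in\cR$ be $p_J$ placed in the degree with $a_\gamma=-v_\gamma(p_J)$. Theorem~\ref{thm:order} shows that $\Cox(M)$ is generated over $O$ by the $P_J$ and the $e_\gamma$, subject to
\[
P_{13}P_{24}=e_{24}P_{12}P_{34}+e_{13}P_{14}P_{23},\qquad \prod_\gamma e_\gamma=\varpi .
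\]
\end{example}

\section{Degree functions on the canonical basis}\label{sec:deg}

In \S\ref{sec:ideals} and \S\ref{sec:mult}, $\gamma$ is an arbitrary coweight.

\subsection{A family of left ideals}\label{sec:ideals}
We call a word $\ii$ \emph{adapted} to $\gamma$ if there is an index $j$ with $\<\beta_l,\gamma\>\le0$ for $l\le j$ and $\<\beta_l,\gamma\>\ge0$ for $l>j$. If $w^{-1}\gamma$ is dominant, then any word that begins with a reduced word for $w$ is adapted to $\gamma$, with $j=\ell(w)$. For an adapted word, put
\begin{equation}\label{eq:d}
d_\gamma(b_\ii(n))=\sum_{l>j}n_l\<\beta_l,\gamma\>.
\end{equation}
For $m\in\Z$, consider the left ideal
\[
J_m^\gamma=\sum_{\<\beta,\gamma\>\ge m}\bU\,\bU_\beta .
\]

\begin{proposition}\label{prop:ideal}
The ideal $J^\gamma_m$ is the $\cA$-span of the $b\in\cB$ with $d_\gamma(b)\ge m$. In particular, $d_\gamma$ does not depend on the adapted word.
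\end{proposition}

\begin{proof}
Write $d(n)$ for the right side of \eqref{eq:d}, and let $J'$ be the span of the $p_\ii(n)$ with $d(n)\ge m$. We first show that $J'=J^\gamma_m$.

Let $\bU'$ and $\bU''$ be the spans of the PBW monomials in the first $j$ and in the last $r-j$ root vectors. Let $\bU''_{\ge m}$ be the sum of the weight spaces of $\bU''$ with $\<\beta,\gamma\>\ge m$. Then $\bU=\bU'\bU''$ and $J'=\bU'\bU''_{\ge m}\subset J^\gamma_m$. By (C1), $\bU''$ is a subalgebra, and its weights pair nonnegatively with $\gamma$. Hence
\[
\bU J'\subset\bU\,\bU''_{\ge m}=\bU'\,\bU''\,\bU''_{\ge m}\subset J',
\]
so $J'$ is a left ideal. If $p_\ii(n)$ has weight $\beta$, then $d(n)\ge\<\beta,\gamma\>$. Thus $J'$ contains the generators of $J^\gamma_m$, and the two ideals agree.

The ideal $J^\gamma_m$ is bar-invariant by definition. The quotient $\bU/J^\gamma_m$ has as a basis the images of the $p_\ii(n')$ with $d(n')<m$. By (C2), the bar involution sends each of these to itself plus a combination of those with larger index.

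Suppose $d(n)\ge m$. The image of $b_\ii(n)$ in the quotient is bar-invariant and has coefficients in $q^{-1}\Z[q^{-1}]$. If it were nonzero, its nonzero coefficient of smallest index would be bar-invariant, which is impossible. So $b_\ii(n)\in J^\gamma_m$. In each weight, these elements span a direct summand of $\bU$ of the same rank as $J^\gamma_m$. Hence they span $J^\gamma_m$.
\end{proof}

The functions $\varepsilon_i$ of (C4) are special cases. The coweight $\gamma=-s_i\omega_i^\vee$ pairs to $1$ with $\alpha_i$ and nonpositively with all other positive roots. A word with $\beta_r=\alpha_i$ is adapted to it, and so
\begin{equation}\label{eq:eps}
\varepsilon_i=d_{-s_i\omega_i^\vee}.
\end{equation}

\subsection{Products and convexity}\label{sec:mult}
We now fix one word $\ii$. We abbreviate $b_\ii(n)^*$ to $b^*_n$ and $d_\gamma(b_\ii(n))$ to $d_\gamma(n)$, whether or not $\ii$ is adapted to $\gamma$.

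Let $\rho^\vee$ be the sum of the fundamental coweights, and put $\gamma_j=s_{i_1}\cdots s_{i_j}\rho^\vee$ for $0\le j<r$. The word $\ii$ is adapted to each $\gamma_j$. So $d_{\gamma_j}$ is a linear form in $n_{j+1},\dots,n_r$, in which $n_{j+1}$ has coefficient $1$. The sum
\[
\kappa=d_{\gamma_0}+\dots+d_{\gamma_{r-1}}
\]
is a linear form with positive integer coefficients.

\begin{proposition}\label{prop:mult}\leavevmode
\begin{enumerate}
\item The element $b^*_{n+n'}$ occurs in $b^*_nb^*_{n'}$ with coefficient $1$.
\item If $b^*_{n''}$ occurs in $b^*_nb^*_{n'}$, then $d_\gamma(n'')\le d_\gamma(n)+d_\gamma(n')$ for all $\gamma$. If moreover $n''\ne n+n'$, then $\kappa(n'')<\kappa(n+n')$.
\item On $\N^r$, each $d_\gamma$ is the maximum of finitely many integral linear forms.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Write the elements of $N$ as ordered products of elements of the root subgroups for $\beta_1,\dots,\beta_r$, with coordinates $z_1,\dots,z_r$. We normalize the coordinates by the specialized root vectors. The basis dual to the PBW basis then consists of the monomials $z^n$. By (C2), $b^*_n$ has leading term $z^n$ in the lexicographic order. This gives (1).

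(2) For $0\ne\phi\in\Z[N]$, decompose $\phi(xy)=\sum_\beta\phi_\beta(x,y)$ according to the weight in $y$. Let $\deg_\gamma\phi$ be the largest value of $\<\beta,\gamma\>$ with $\phi_\beta\ne0$. Clearly $\deg_\gamma(\phi\psi)\le\deg_\gamma\phi+\deg_\gamma\psi$.

We have $\phi_\beta\ne0$ exactly when $\phi$ does not vanish on $\bU\bU_\beta$. Thus $\deg_\gamma\phi\ge m$ exactly when $\phi$ does not vanish on $J^\gamma_m$. By Proposition~\ref{prop:ideal}, $\deg_\gamma\phi$ is the maximum of $d_\gamma(b)$ over the $b^*$ that occur in $\phi$. The first inequality follows.

Apply it to the $\gamma_j$. We get $d_{\gamma_j}(n'')\le d_{\gamma_j}(n+n')$ for all $j$. These $r$ linear forms are linearly independent, so one of the inequalities is strict unless $n''=n+n'$.

(3) By (C3) and \eqref{eq:d}, $d_\gamma$ extends to a continuous function on $\R^r$ that is integral linear on each cone of a finite rational fan. By (1) and (2), it is subadditive on $\N^r$. By homogeneity and continuity it is convex on $\R^r_{\ge0}$. It is therefore the maximum of its linear pieces there.
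\end{proof}

\subsection{Pl\"ucker coordinates for the dual group}
We return to $\gamma\in\Gamma$. The coweights of $G$ are the weights of $\check G$, and each root $\beta$ of $G$ is a cocharacter $t\mapsto t^\beta$ of $\check G$. Let $\check N\subset\check B$ be the positive unipotent and Borel subgroups. Let $\bar s_i$ be the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ in the $i$-th root $\mathrm{SL}_2$, and define $\bar w$ using reduced words.

Let $\check V$ be the representation of $\check G$ with highest weight $\mu$ and highest weight vector $\eta_\mu$. It has the basis $\eta_\gamma=\bar w\eta_\mu$, where $\gamma=w\mu$ runs through $\Gamma$.

For a general element $y$ of the negative unipotent subgroup, there is a unique $z\in\check N$ with $y\check B=z\bar w_0\check B$. Define
\[
\Delta_\gamma(y)=\text{the coefficient of $\eta_\mu$ in }z\eta_\gamma .
\]
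These are the Pl\"ucker coordinates of a point in the closed orbit of $\check G$ on the lines of $\check V^*$.

The next statement is a form of the Chamber Ansatz; compare \cite{BZ,Ka}. We include the proof in order to fix the conventions.

\begin{proposition}\label{prop:dual}
For every word $\ii$, the function $\Delta_\gamma(\check y_\ii(t))$ is subtraction-free. The value of its tropicalization at $n$ depends only on $b=b_\ii(n)$, and equals
\[
\Delta_\gamma^{\rm trop}(b)=\<\wt b,\gamma\>-d_\gamma(b).
\]
\end{proposition}

\begin{proof}
Let $\gamma=w\mu$ and $j=\ell(w)$. By (C3), we may assume that $\ii$ begins with a reduced word for $w$. By \eqref{eq:d}, it then suffices to prove
\begin{equation}\label{eq:mono}
\Delta_\gamma(\check y_\ii(t))=\prod_{l\le j}t_l^{\<\beta_l,\gamma\>}.
\end{equation}

Write $\check y_\ii(t)=y'y''$, where $y'$ is the product of the first $j$ factors. A computation in $\mathrm{SL}_2$ gives $\check y_i(t)\in\check N\bar s_it^{\alpha_i}\check N$. Since the word is reduced,
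\[
y'=z'h\bar wx,\qquad\text{with } z',x\in\check N\text{ and } h=\prod_{l\le j}t_l^{-\beta_l}.
\]
The element $xy''$ lies in the Bruhat cell of $w^{-1}w_0$. So $xy''\check B=x'\bar w^{-1}\bar w_0\check B$ for some $x'\in\check N\cap\bar w^{-1}\check N\bar w$. It follows that $z=z'\cdot h\bar wx'\bar w^{-1}h^{-1}$.

The second factor lies in $\bar w\check N\bar w^{-1}$ and fixes $\eta_\gamma$. Hence
\[
z\eta_\gamma=z'\eta_\gamma=\gamma(h)^{-1}y'\eta_\mu .
\]
The coefficient of $\eta_\mu$ in $y'\eta_\mu$ is $1$. This proves \eqref{eq:mono}.
\end{proof}

\section{Proof of the structure theorem}

\subsection{The order formula}\label{sec:order}
For $\lambda\in\Lambda$, $\gamma\in\Gamma$ and $b\in\cB$, put
\[
m_\gamma(\lambda,b)=\<\lambda,\mu\>-\<w_0\lambda,\gamma\>-d_\gamma(b).
\]
By Proposition~\ref{prop:dual}, this equals $\<\lambda,\mu\>-\<\nu_b,\gamma\>+\Delta^{\rm trop}_\gamma(b)$. So the following is Theorem~\ref{thmC}.

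\begin{theorem}\label{thm:order}
Let $\lambda\in\Lambda$ be dominant and let $f=\sum_{b\in\cB(\lambda)}c_b\,b^*_\lambda$ with $c_b\in L$. Then for all $\gamma\in\Gamma$,
\[
v_\gamma(f)=\min_b\big(\val(c_b)+m_\gamma(\lambda,b)\big).
\]
\end{theorem}

\begin{proof}
Write $\gamma=w\mu$ and $V=V(\lambda)\otimes O$, with weight spaces $V_\nu$. Let $V^\gamma\subset V$ be the $O$-span of $I\dot w\xi_\lambda$. By \eqref{eq:min}, $v_\gamma(f)\ge0$ exactly when $f(V^\gamma)\subset O$. We compute $V^\gamma$.

Two elements of $G(O)$ with the same image in $X(O)$ send $\xi_\lambda$ to vectors that differ by a unit. So by \eqref{eq:orbits}, $V^\gamma$ is spanned by $N(O)N_\gamma(\varpi O)\dot w\xi_\lambda$.

Since $k$ is infinite, a polynomial with integral values on $O^l$ has integral coefficients. Testing against linear forms, we see that the values of a polynomial map $O^l\to V$ have the same $O$-span as its coefficients. We apply this twice.

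First consider $N_\gamma(\varpi O)\dot w\xi_\lambda$. Its span is generated by the vectors $\varpi^mx\,\dot w\xi_\lambda$, where $x$ is a divided power monomial of total degree $m$ in the root vectors of $N_\gamma$. The line through $\dot w\xi_\lambda$ is stable under $\dot wP\dot w^{-1}$, so by the PBW theorem the vectors $x\,\dot w\xi_\lambda$ span $V$. Every root of $N_\gamma$ pairs to $-1$ with $\gamma$; this is where we use that $\mu$ is minuscule. Hence the vectors with $x$ of degree $m$ span the sum of the $V_\nu$ with $\<w\lambda-\nu,\gamma\>=m$.

Next, the span of the $N(O)$-translates of a submodule is the $\bU_O$-module that it generates. Therefore
\[
V^\gamma=\sum_\nu\varpi^{\<w\lambda-\nu,\gamma\>}\,\bU_OV_\nu .
\]

For $\nu=w_0\lambda+\beta$ we have $V_\nu=(\bU_O)_\beta\,\dot w_0\xi_\lambda$. Put $c=\<w\lambda-w_0\lambda,\gamma\>=\<\lambda,\mu\>-\<w_0\lambda,\gamma\>$. Then the exponent above is $c-\<\beta,\gamma\>$, and
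\[
V^\gamma=\sum_m\varpi^{c-m}\,O\cdot J^\gamma_m\,\dot w_0\xi_\lambda
=\bigoplus_{b\in\cB(\lambda)}\varpi^{c-d_\gamma(b)}\,O\cdot b\,\dot w_0\xi_\lambda ,
\]
by Proposition~\ref{prop:ideal} and (C4). Thus $v_\gamma(f)\ge0$ exactly when $\val(c_b)+m_\gamma(\lambda,b)\ge0$ for all $b$. Multiplying $f$ by powers of $\varpi$ gives the formula.
\end{proof}

\subsection{The semigroup}\label{sec:semi}
We identify $\cB$ with $\N^r$ through the fixed word $\ii$. Let $S$ be the set of all $s=(\lambda,a,n,m)\in\Lambda\times\Z^\Gamma\times\N^r\times\Z$ such that
\begin{equation}\label{eq:cone}
\varepsilon_i(n)\le\lambda^*_i\ \text{ for all }i,\qquad m+a_\gamma+m_\gamma(\lambda,n)\ge0\ \text{ for all }\gamma\in\Gamma .
\end{equation}
The first inequalities force $\lambda$ to be dominant. By \eqref{eq:eps} and Proposition~\ref{prop:mult}(3), each inequality is equivalent to finitely many linear ones. So $S$ is the set of lattice points of a rational polyhedral cone. It contains $\mathbf e=(0,0,0,1)$.

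For $s\in S$, let $\theta_s$ be the element $\varpi^m\,b_\ii(n)^*_\lambda$ placed in degree $(\lambda,a)$. Call $s$ \emph{minimal} if $s-\mathbf e\notin S$. Every element of $S$ is uniquely the sum of a minimal element and an element of $\N\mathbf e$. Theorem~\ref{thm:order} says that the $\theta_s$ with $s$ minimal form an $O$-basis of $\cR$.

We also need rings obtained by restricting the grading. Let $C$ be the set of lattice points of a rational polyhedral cone in $\R^l$, and let $\delta\colon\Z^l\to\Lambda\times\Z^\Gamma$ be a homomorphism. Put
\[
\cR(C,\delta)=\bigoplus_{c\in C}\cR_{\delta(c)},\qquad S(C,\delta)=\{(c,n,m)\mid c\in C,\ (\delta(c),n,m)\in S\}.
\]
The ring $\cR$ itself is of this form.

\begin{theorem}\label{thm:ring}
The ring $\cR(C,\delta)$ has an algebra filtration indexed by $\N$ with
\[
\gr\cR(C,\delta)\cong O[S(C,\delta)]/(\chi^{\mathbf e}-\varpi).
\]
It is a finitely generated Cohen--Macaulay $O$-algebra.
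\end{theorem}

\begin{proof}
Let $F_p$ be the $O$-span of the $\theta_s$ with $\kappa(n)\le p$. By Proposition~\ref{prop:mult},
\[
\theta_s\theta_{s'}=\theta_{s+s'}+\sum_{s''}c_{s''}\theta_{s''},\qquad c_{s''}\in\Z .
\]
Here each $s''$ differs from $s+s'$ only in its $\N^r$-coordinate $n''$, and $\kappa(n'')<\kappa(n+n')$. The inequalities $d_\gamma(n'')\le d_\gamma(n)+d_\gamma(n')$ show that $s''$ satisfies \eqref{eq:cone}.

So the filtration is multiplicative. Sending $\chi^s$ to the class of $\theta_s$ in $\gr_{\kappa(n)}$ defines a homomorphism
\[
O[S(C,\delta)]/(\chi^{\mathbf e}-\varpi)\longrightarrow\gr\cR(C,\delta).
\]
Both sides are free over $O$ on the minimal elements, so it is an isomorphism.

The semigroup $S(C,\delta)$ is the set of lattice points of a rational polyhedral cone. It is finitely generated by Gordan's lemma, and its algebra over any field is Cohen--Macaulay by Hochster's theorem \cite{Ho}. Hence the flat $O$-algebra $O[S(C,\delta)]$ is Cohen--Macaulay. It is a domain, so its quotient by $\chi^{\mathbf e}-\varpi$ is Cohen--Macaulay as well. Now apply Lemma~\ref{lem:filt}.
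\end{proof}

\subsection{Factoriality}
In view of \S\ref{sec:cox}, the next result completes the proof of Theorem~\ref{thmB}.

\begin{theorem}\label{thm:UFD}
The ring $\cR$ is factorial and Gorenstein.
\end{theorem}

\begin{proof}
An element $f\in\cR_{(\lambda,a)}$ is divisible by $e_\gamma$ exactly when $v_\gamma(f)+a_\gamma>0$. Since $v_\gamma$ is a valuation and the grading group is torsion-free, $e_\gamma$ is a prime element.

Inverting all the $e_\gamma$ gives a Laurent polynomial ring over $\bigoplus_\lambda R_\lambda\otimes L$. The latter is the Cox ring of the smooth variety $X_L$, whose Picard group is free, so it is factorial \cite{EKW}. As $\cR$ is Noetherian, it is factorial by Nagata's criterion. A factorial Cohen--Macaulay quotient of a regular ring is Gorenstein \cite[3.3.19]{BH}.
\end{proof}

\section{The geometry of Iwahori models}

\subsection{Cohen--Macaulayness}

\begin{theorem}\label{thm:CM}
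Let $\cX$ be an Iwahori model and let $E$ be a Weil divisor on $\cX$. Then $\bigoplus_{j\ge0}\cO_\cX(jE)$ is finitely generated and Cohen--Macaulay. In particular, $\cX$ and $\cX_k$ are Cohen--Macaulay.
\end{theorem}

\begin{proof}
Let $U\subset\cX$ be a nonempty affine open subset. The complement of the affine open subset $U_L$ of $X_L$ has pure codimension one. So it is the zero set of some $f\in R_\lambda\otimes L$. Define $D=(\lambda,a)$ by
\[
v_\gamma(f)+a_\gamma=\begin{cases}0,&\gamma\in\Gamma_U,\\1,&\gamma\notin\Gamma_U.\end{cases}
\]
Then $f\in\cR_D$.

Choose an isomorphism $\cO(E)|_{X_L}\cong\cL_{\lambda'}$. By normality and Proposition~\ref{prop:comp}, there is $a'\in\Z^\Gamma$ such that for all $j$,
\[
H^0(U,\cO(jE))=\{h\in H^0(U_L,\cL_{j\lambda'})\mid v_\gamma(h)+ja'_\gamma\ge0\text{ for all }\gamma\in\Gamma_U\}.
\]
Put $D'=(\lambda',a')$. For $h\in H^0(U_L,\cL_{j\lambda'})$ and large $l$, the section $hf^l$ is regular on $X_L$. For large $l$ it also satisfies the inequalities defining $\cR_{jD'+lD}$ at all $\gamma\notin\Gamma_U$. The inequalities at $\gamma\in\Gamma_U$ are those displayed above. Hence
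\[
H^0(U,\cO(jE))=\bigcup_{l\ge0}f^{-l}\,\cR_{jD'+lD}.
\]

Take $C=\N^2$ and $\delta(j,l)=jD'+lD$, and regard $f$ as an element of degree $(0,1)$. We have shown that
\[
\cR(C,\delta)[f^{-1}]\cong\Big(\bigoplus_{j\ge0}H^0(U,\cO(jE))\Big)[f,f^{-1}],
\]
a Laurent polynomial ring. The first assertion now follows from Theorem~\ref{thm:ring}. For $E=0$ the algebra is a polynomial ring over $\cO_\cX$, so $\cX$ is Cohen--Macaulay. So is the Cartier divisor $\cX_k$.
\end{proof}

\subsection{Projective models}
For $D=(\lambda,a)$ with $\cL_\lambda$ ample, put
\[
\cR(D)=\bigoplus_{j\ge0}\cR_{jD},\qquad \cX_D=\Proj\cR(D).
\]
Let $\mathfrak p_\gamma\subset\cR(D)$ be the homogeneous prime ideal whose part of degree $j$ is given by $v_\gamma(f)+ja_\gamma>0$. Since the $v_\gamma$ take integer values and $v_\gamma(\varpi)=1$,
\begin{equation}\label{eq:radical}
\varpi\cR(D)=\bigcap_{\gamma\in\Gamma}\mathfrak p_\gamma .
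\end{equation}

Choose generators $s_1,\dots,s_e$ of the semigroup $S$, and let $D_1,\dots,D_e$ be their degrees in $\Lambda\times\Z^\Gamma$. By the proof of Theorem~\ref{thm:ring}, the $\theta_{s_i}$ generate $\cR$. Let $\Phi(D)$ be the set of all $J\subset\{1,\dots,e\}$ such that $D$ is a combination of the $D_i$, $i\in J$, with strictly positive rational coefficients.

\begin{theorem}\label{thm:class}
The projective Iwahori models are exactly the schemes $\cX_D$. The model $\cX_D$ depends only on $\Phi(D)$. In particular, there are finitely many projective Iwahori models.
\end{theorem}

\begin{proof}
The ring $\cR(D)$ is finitely generated and flat over $\cR_0=O$. So $\cX_D$ is flat and projective, with generic fibre $X_L$. Its special fibre is reduced by \eqref{eq:radical}. The lattices $\cR_{jD}$ are stable under $I$ by \eqref{eq:min}. A function on $G_L$ with integral values on $I$ is regular on $\cI$, so these lattices are representations of $\cI$. Thus $\cX_D$ is an Iwahori model.

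Conversely, let $\cX$ be a projective Iwahori model with an ample line bundle $\cL$, and let $\cL|_{X_L}\cong\cL_\lambda$. By normality and Proposition~\ref{prop:comp}, there are integers $a_\gamma$, $\gamma\in\Gamma_\cX$, such that
\[
H^0(\cX,\cL^j)=\{f\in R_{j\lambda}\otimes L\mid v_\gamma(f)+ja_\gamma\ge0\text{ for all }\gamma\in\Gamma_\cX\}.
\]
The section ring of $\cL$ is finitely generated. For $\gamma\notin\Gamma_\cX$, choose $a_\gamma$ so large that the same inequality holds on a set of homogeneous generators. It then holds on the whole ring. So the section ring is $\cR(D)$, and $\cX=\cX_D$.

Each $\cR_{jD}$ is spanned by monomials in the $\theta_{s_i}$. Hence $\cX_D$ is covered by the nonvanishing loci of the monomials $f$ of degree $jD$ with $j>0$. The supports of these monomials are exactly the sets $J\in\Phi(D)$. The coordinate ring of the nonvanishing locus of $f$ is
\[
A_J=\cR[f^{-1}]_0=\cR[\theta_{s_i}^{-1}:i\in J]_0\subset L(X),
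\]
which depends only on $J$. An integral separated scheme with function field $L(X)$ is determined by the subrings of $L(X)$ given by an affine open cover. So $\Phi(D)$ determines $\cX_D$.
\end{proof}

\subsection{The special fibre}
Fix $D=(\lambda,a)$ with $\cL_\lambda$ ample. We extend $\varepsilon_i$ and $m_\gamma$ to piecewise linear functions on $\R^r_{\ge0}$, and put
\[
\Pi=\{x\in\R^r_{\ge0}\mid\varepsilon_i(x)\le\lambda_i^*\text{ for all }i\}.
\]
The lattice points of $j\Pi$ index a basis of $R_{j\lambda}$. Hence $\Pi$ is a rational convex polytope of dimension $d$. It is covered by the polyhedral sets
\[
\Pi_\gamma=\{x\in\Pi\mid a_\gamma+m_\gamma(\lambda,x)\le a_{\gamma'}+m_{\gamma'}(\lambda,x)\text{ for all }\gamma'\in\Gamma\}.
\]
Let $Y_\gamma\subset\cX_D$ be the closed subscheme defined by $\mathfrak p_\gamma$. By \eqref{eq:radical}, the special fibre is the union of the $Y_\gamma$. If $Y_\gamma$ is nonempty, it is the centre of $v_\gamma$.

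\begin{theorem}\label{thm:poly}
For every nonempty subset $\Sigma\subset\Gamma$, the scheme-theoretic intersection $\bigcap_{\gamma\in\Sigma}Y_\gamma$ is reduced and has the same dimension as $\bigcap_{\gamma\in\Sigma}\Pi_\gamma$. One of them is empty exactly when the other is. In particular, $v_\gamma$ is a component of the special fibre of $\cX_D$ exactly when $\dim\Pi_\gamma=d$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:order}, $\mathfrak p_\gamma$ is spanned by the $\theta_s$ for which the $\gamma$-th inequality in \eqref{eq:cone} is strict. So the ring $Q=\cR(D)/\sum_{\gamma\in\Sigma}\mathfrak p_\gamma$ has as a $k$-basis the $\theta_s$ for which equality holds at all $\gamma\in\Sigma$. In degree $j>0$, these are indexed by the lattice points of $j\bigcap_{\gamma\in\Sigma}\Pi_\gamma$. This determines the Hilbert function of $Q$ and gives the statements on dimension and emptiness.

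The set of these $s$ is stable under positive multiples. So, for the filtration induced from Theorem~\ref{thm:ring}, $\gr Q$ is a quotient of a semigroup algebra over $k$ by a monomial ideal, in which no nonzero monomial is nilpotent. Such a ring is reduced, being graded by a torsion-free group. By Lemma~\ref{lem:filt}, $Q$ is reduced.
\end{proof}

For $\cX_D=M$, the theorem realizes the intersection pattern of the maximal Bruhat intervals in the admissible set by subsets of a convex polytope. By Theorem~\ref{thmC}, $\Pi_\gamma$ is the region where the shifted tropical Pl\"ucker coordinate indexed by $\gamma$ is the smallest one.

\subsection{Small modifications and Shimura varieties}

\begin{corollary}\label{cor:Q}
Every Iwahori model $\cX$ admits an equivariant projective morphism $\cX'\to\cX$ that is an isomorphism in codimension one, such that $\cX'$ is a $\Q$-factorial Iwahori model.
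\end{corollary}

\begin{proof}
Let $E$ be a Weil divisor and put $\cX_1=\Proj_\cX\bigoplus_{j\ge0}\cO(jE)$. By Theorem~\ref{thm:CM}, it is projective over $\cX$. It agrees with $\cX$ over the regular locus, which contains the generic fibre and all points of codimension one.

As in \eqref{eq:radical}, the ideal generated by $\varpi$ in this algebra is the intersection of the primes defined by the $v_\gamma$, $\gamma\in\Gamma_\cX$. So $\cX_1$ has reduced special fibre and no new components. The strict transform of $E$ is $\Q$-Cartier, because $\cO_{\cX_1}(j)$ is invertible for sufficiently divisible $j$.

The sheaf $\cO(E)$ is $\cI$-equivariant. Indeed, its two pullbacks to $\cI\times\cX$ are reflexive, and the $G$-linearization identifies them on the generic fibre. The divisor of this identification is a combination of the divisors $\cI_k\times Y$, where $Y$ runs through the components of $\cX_k$. Restriction to the identity section shows that it is zero. The same holds for each $\cO(jE)$, compatibly with products. Hence $\cX_1$ is an Iwahori model.

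The class group of $\cX$ is finitely generated, and it is unchanged by this construction. Repeat the construction for a finite set of generators.
\end{proof}

\begin{corollary}\label{cor:Sh}
Let $\mathcal S$ be an integral model over $O$ of a Shimura variety with Iwahori level at $p$, for a group that splits over an unramified extension of $\Q_p$. Assume that $\mathcal S$ has a local model diagram with local model $M$; see \cite{KPZ} for such diagrams. Then there is a projective morphism $\mathcal S'\to\mathcal S$ with the following properties.
\begin{enumerate}
\item It is an isomorphism in codimension one and on generic fibres.
\item The scheme $\mathcal S'$ is Cohen--Macaulay with reduced special fibre.
\item The strict transform of the closure of each maximal Kottwitz--Rapoport stratum is $\Q$-Cartier.
\end{enumerate}
\end{corollary}

\begin{proof}
The diagram consists of a smooth surjection $\widetilde{\mathcal S}\to\mathcal S$ and a smooth morphism $\widetilde{\mathcal S}\to M$. The closures in (3) and the components of $M_k$ have the same preimages in $\widetilde{\mathcal S}$. The construction in the proof of Corollary~\ref{cor:Q} commutes with smooth pullback. Apply it to these divisors one after another. Finite generation of the algebras, and the properties (1)--(3), can be checked on the smooth cover, where they follow from Theorem~\ref{thm:CM} and that proof.
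\end{proof}

\subsection{Symbolic powers}
Symbolic powers of determinantal ideals, and their Rees algebras, were described by De Concini--Eisenbud--Procesi \cite{DEP} and Bruns--Conca \cite{BC}. The order formula treats all Schubert varieties of $X_k$ simultaneously. Let $\mathcal J_\gamma^{(c)}$ be the $c$-th symbolic power of the ideal sheaf of $X_\gamma$ in $X_k$.

\begin{corollary}\label{cor:symb}
The $k$-algebra
\[
\bigoplus_{\lambda\in\Lambda}\ \bigoplus_{c\in\N^\Gamma}H^0\Big(X_k,\ \cL_\lambda\otimes\bigcap_{\gamma\in\Gamma}\mathcal J_\gamma^{(c_\gamma)}\Big)
\]
is finitely generated and Cohen--Macaulay. Its piece of degree $(\lambda,c)$ has as a basis the $b^*_\lambda$ with $m_\gamma(\lambda,b)\ge c_\gamma$ for all $\gamma$.
\end{corollary}

\begin{proof}
Take $O=k[[\varpi]]$. For $f\in R_\lambda\otimes k$, the number $v_\gamma(f)$ is the order of vanishing of $f$ along $X_\gamma$, by \S\ref{sec:val}. The statement on bases is then Theorem~\ref{thm:order}. The basis is indexed by the elements of $S$ with $m=0$ and $a=-c\le0$, which are the lattice points of a rational polyhedral cone. As in the proof of Theorem~\ref{thm:ring}, the filtration by $\kappa$ has the algebra of this semigroup over $k$ as its associated graded ring. We conclude by Hochster's theorem and Lemma~\ref{lem:filt}.
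\end{proof}

\end{document}
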